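# Detection of a Planted Self-Avoiding Walk and the Quenched Connective Constant in Dimension Three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the detection of a self-avoiding path planted in bond percolation on $\mathbb Z^3$. For every $p<1$, we show that the errors of the likelihood-ratio test are exponentially small in the length of the path. As the likelihood ratio is the normalized number of open self-avoiding paths, the quenched connective constant is strictly smaller than the annealed one. This proves a conjecture of Lacoin, based on predictions of Le Doussal and Machta. No assumption is made on the critical exponents of the walk.

## Introduction

This paper concerns the number $Z_L$ of open self-avoiding paths of length $L$ from the origin, in bond percolation on $\mathbb Z^3$ with parameter $p$. Its expectation grows at rate $p\mu$, the *annealed* connective constant. When the origin is in the infinite cluster, $\mu(p)=\limsup Z_L^{1/L}$ is the *quenched* connective constant. We prove that $\mu(p)<p\mu$, however small the fraction of closed edges.

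The effect of dilution on the self-avoiding walk has been debated in physics since [CK81], where it is examined through the Harris criterion. Le Doussal and Machta [LDM91] predicted that any dilution changes the behavior of the walk in dimensions two and three. Lacoin [Lac14a] showed that $\mu(p)$ is almost surely constant, proved $\mu(p)<p\mu$ on $\mathbb Z^2$, and conjectured the same on $\mathbb Z^3$. In high dimension he obtained a gap for $p$ near the percolation threshold [Lac14b]. Random conductances are treated in [CS16].

To our knowledge, the closest result on $\mathbb Z^3$ is conditional. If the displacement exponent of the walk is below $2/3$, then $Z_L/\mathbf EZ_L\to0$ in probability [Lac14a]. This does not separate the two constants, and its hypothesis is far beyond the known sub-ballisticity estimates [DH13, APPP26].

We take the point of view used by Berthet [Ber15] for random satisfiability. There, the normalized number of solutions is the likelihood ratio of a planted model to a null model. Variables that occur twice make the planted model detectable, and this separates the quenched and annealed averages. Here the solutions are paths, and the coincidences are the sites shared by two independent walks.

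Detection of paths has been studied in [ACHZ08, BP13]. Some random paths in $\mathbb Z^3$ cannot be detected at weak signal [BPP98, BP13], so a proof must use a specific property of the self-avoiding walk. We use that it has maximal entropy. An undetectable walk rarely meets an independent copy of itself, so its pieces can be glued together cheaply. It is also too stretched to be diffusive, so a well-chosen gluing point can be partly located afterwards. Together these facts produce more self-avoiding walks than exist.

Several tools come from elsewhere. The union bound in Lemma 2.2 is a form of the coarse-graining of [Lac14a]. Lemma 2.3(a) is a change of density in the spirit of the Maurey–Nikishin theorem, which Shamov [Sha16] applied to random shifts. Lemma 3.2 combines the crossing tree of [JS04] with a betting argument as in [Vov12]. The rerouting in Lemma 3.3 follows the linkage method of [RS95].

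Section 1 describes the testing problem. Section 2 contains the main theorem and reduces it to the non-existence of a certain stationary walk, which is proved in Section 3. Other environments are discussed in Section 4. The lemmas are proved in Appendix A.

### Notations for self-avoiding walks

A walk is a nearest-neighbor path in $\mathbb Z^3$. In concatenations and entropies it is identified with its sequence of steps. We write $\gamma[a,b]$ for a portion of $\gamma$ and $|\gamma|$ for its length. Let $c_L$ be the number of self-avoiding walks of length $L$ from $0$, and let $\mu=e^h=\lim c_L^{1/L}$. By [HW62],
$$e^{hL}\le c_L\le e^{hL+C\sqrt L}.\tag{0.1}$$

The cube of center $x$ and radius $r$ for the sup norm $|\cdot|$ is $B(x,r)$, and $B(r)=B(0,r)$. The *depth* of $y$ in $B(x,r)$ is $r-|y-x|$. Lattice symmetries are the 48 isometries of $\mathbb Z^3$ fixing $0$. The *intensity* of a random set $\Gamma$ is $g_\Gamma(x)=\mathbf P(x\in\Gamma)$, and $\|\cdot\|$ is the $\ell^2$ norm. Constants $c,C>0$ may depend on $p$.

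Entropies are in nats. We bound them by $H(X\mid Y)\le\mathbf E[-\log q(X\mid Y)]$, valid for any sub-probability kernel $q$. We call the right side the *cost* of describing $X$ given $Y$.

## 1. Problem description

Let $\mathbf P_{\rm null}$ be bond percolation with parameter $p\in(0,1)$. For a self-avoiding walk $\gamma$ of length $L$ from $0$, let $\mathbf P_\gamma$ be the same law with the edges of $\gamma$ forced open. Given a configuration $\omega$, we test
$$H_0:\ \omega\sim\mathbf P_{\rm null},\qquad H_1:\ \omega\sim\mathbf P_{\rm planted}=\frac1{c_L}\sum_\gamma\mathbf P_\gamma .$$
The density of $\mathbf P_\gamma$ is $p^{-L}\mathbf 1\{\gamma\text{ open}\}$, so
$$\frac{d\mathbf P_{\rm planted}}{d\mathbf P_{\rm null}}=\frac{Z_L}{\mathbf EZ_L},\tag{1.1}$$
where $\mathbf EZ_L=p^Lc_L$ is computed under the null.

If the walk were known to stay in $B(R)$, one could count the open edges in this cube. The signal is of order $L$ and the noise of order $R^{3/2}$, so this test succeeds when $R\ll L^{2/3}$. No such confinement is known, and we will use the remark in the other direction: a walk that escapes detection spends at most about $R^{3/2}$ steps in $B(R)$.

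## 2. Detection of the planted walk

### 2.1 Likelihood-ratio test

**Theorem 2.1.** *For every $p\in(0,1)$ there is $c>0$ such that, for $L$ large enough,*
$$\mathbf P_{\rm null}\big(Z_L\ge e^{-cL}\,\mathbf EZ_L\big)\le e^{-cL}.\tag{2.1}$$
*Consequently, both errors of the test $\mathbf 1\{Z_L>\mathbf EZ_L\}$ are at most $2e^{-cL}$. Moreover $\mu(p)\le e^{-c}p\mu$ for every supercritical $p<1$.*

**Proof.** If (2.1) fails for every $c$, Lemma 2.2 below provides a hidden law of maximal entropy. Theorem 3.1 states that there is none. This proves (2.1), which bounds the type I error. By (1.1), the type II error is
$$\mathbf E\big[(Z_L/\mathbf EZ_L)\mathbf 1\{Z_L\le \mathbf EZ_L\}\big]\le2e^{-cL}.$$
The last claim follows from the Borel–Cantelli lemma. ∎

### 2.2 Coincidence statistics

Fix $\sigma\in(0,1)$. A *statistic* is a nonzero entire function $F$ of finitely many variables $(z_x)_{x\in\mathbb Z^3}$, with nonnegative Taylor coefficients. Its norm $\|F\|$ is the $\ell^2$ norm of the coefficients, which is also its $L^2$ norm on the torus $\{|z_x|=1\}$. Its value on a set is $F[\Gamma]=F(\sigma\mathbf 1_\Gamma)$. A random set $\Gamma$ is *$\Lambda$-hidden* if, for all statistics $F$ and all $\lambda>0$,
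$$\mathbf P\big(F[\Gamma]\ge\lambda\|F\|\big)\le\Lambda\lambda^{-2/3}.$$
This property passes to subsets, translates and mixtures.

Consider the law $\nu$ of a bi-infinite self-avoiding walk $\gamma$ with $\gamma_0=0$ and stationary steps, invariant under lattice symmetries and time reversal. We call it a *hidden law of maximal entropy* if, for some $\sigma$ and $C$:

- **(H1)** $H(\gamma[0,k])\ge hk$ for all $k$;
- **(H2)** $\gamma\cap B(r)$ is $Cr^3$-hidden for all $r\ge1$.

**Lemma 2.2.** *If (2.1) fails for every $c>0$, there is a hidden law of maximal entropy.*

The next lemma turns (H2) into bounds on coincidences.

**Lemma 2.3.** *Let $\Gamma,\Gamma'$ be independent random subsets of a finite set, and let $\Lambda\ge2$.*

*(a) Suppose that, for some $\lambda$ and all $F$, both sets satisfy $\mathbf P(F[\cdot]\ge\lambda\|F\|)\le\delta$. Then*
$$\mathbf P(|\Gamma\cap\Gamma'|\ge u)\le2\delta+16\lambda^2(1+\sigma^2)^{-u}.$$
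*If both are $\Lambda$-hidden, this probability is at most $C\Lambda e^{-cu}$. In that case $(\mathbf E|\Gamma\cap\Gamma'|^2)^{1/2}$ and $\|g_\Gamma\|^2$ are at most $C\log\Lambda$.*

*(b) For a finite set $Q$ and $0<u\le|Q|$, there is a statistic with $F[\Gamma]\ge e^{\sigma^2u^2/(8|Q|)}\|F\|$ whenever $|\Gamma\cap Q|\ge u$.*

*(c) Let $\Gamma$ be $\Lambda$-hidden. Partition $\mathbb Z^3$ into finite cells, and let $D$ range over the nonempty subsets of cells. If $a_D\ge0$ and $\sum_{D\subset Q}a_D\le1$ for each cell $Q$, then*
$$\sum_Da_D\,\sigma^{|D|}\,\mathbf P(D\subset\Gamma)\le2\sum_Da_D^2+C\log\Lambda .$$
*If $|Q|^q\sup g_\Gamma\le1$ for each cell, then $\sum_{|D|=q}\mathbf P(D\subset\Gamma)^2\le C_q\log\Lambda$.*

## 3. Cutting and gluing a hidden walk

**Theorem 3.1.** *There is no hidden law of maximal entropy on $\mathbb Z^3$.*

Throughout this section we suppose that $\gamma$ has such a law. Let $M$ be the constant of Lemma 3.2, let $K\to\infty$, and set
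$$R=M^K,\quad n=(4R)^3,\quad \rho_0=(\log n)^{130},\quad\rho_1=\rho_0^3,\quad n_0=\lceil(\log n)^{10^6}\rceil,\quad n_1=n_0^{15}.$$
We show that a cut can be made to gain $c\log n$ in entropy, while gluing loses only $o(\log n)$.

### 3.1 Choice of the cut

The following rule stops a walk that leaves $B(R)$ faster than diffusively. If the future is then replaced by an independent symmetric one, the new walk carries information on where the stop occurred. Let $e(y)$ be the first time at which $y$ leaves $B(R)$.

**Lemma 3.2.** *There is an integer $M$ such that the following holds for $1\le k_0=o(K)$. A randomized rule reads an unbounded walk $y$ from $0$. With probability $\Phi(\xi\mid y)$ it returns a transcript $\xi$, from a set of size $C^K$, and a time $t<e(y)$. There is a score $\Psi(\xi,y)$, with $|\Psi|\le CK$, such that:*

*(a) $\Phi(\xi\mid y)$ and $t$ are determined by $\xi$ and $y[0,t]$, and $\Psi$ by $\xi$ and $y[0,e(y)]$.*

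*(b) $\sum_\xi\Phi(\xi\mid y)e^{\Psi(\xi,y)}\le1$ for every $y$.*

*(c) Let $y$ be random with $\mathbf E\log e(y)\le1.6\log R$, and draw $\xi$ by the rule. Let $\beta$ be a finite walk from $0$, independent of $(y,\xi)$ and distributed as $-\beta$. Let $y'$ be a further walk. Suppose that, on an event $\mathcal G$ of probability $1-o(1)$:*

- *$y'[0,t]=y[0,t]$;*
- *for each $u\in[t,e(y')]$, the set $y'[t,u]$ is within Hausdorff distance $M^{k_0}/2$ of an initial segment of $y_t+\beta$.*

*Then $\mathbf E[\Psi(\xi,y')\mathbf 1_{\mathcal G}]\ge cK$.*

### 3.2 Gluing and repair

An *anchor* is a random time $T\in[0,n]$ such that the law of $(\gamma,T)$ is invariant under lattice symmetries. Independently, take $\tau$ uniform in $\{0,\dots,n_1\}$ and $\ell$ uniform in $\{N+1,\dots,2N\}$, where $N$ is given by Lemma 3.4. Put $\theta=T+\tau$.

A *long piece* is $A=\gamma[-\ell,\theta]$. A *short piece* $S$ is the initial segment of an independent copy of $\gamma$, with length uniform in $\{1,\dots,n_0\}$. Let $\Gamma$ be the concatenation of independent pieces $A_1,S_1,\dots,A_N,S_N$. Each time of $\Gamma$ is labeled by its piece, a junction belonging to the earlier piece. The pair $A_iS_i$ is the $i$-th *block*.

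A site is *multiple* if $\Gamma$ visits it more than once. A cube of radius $r$ is *crowded* if it receives more than $r^{1.6}$ visits or contains more than $r^{1/40}$ multiple sites. For a multiple site $x$, let $\rho(x)\ge1$ be the largest power of two $r\le\rho_1$ such that $B(x,r)$ is crowded. We call $\Gamma$ *repairable* if $\rho(x)\le\rho_0$ for all multiple $x$.

**Lemma 3.3.** *If $\Gamma$ is repairable, there are disjoint cubes $Q$, of radii $r_Q\le\rho_1/4$, with*
$$\mathcal C:=\sum_Qr_Q^3\le C\sum_{x\text{ multiple}}\rho(x)^6 .$$
*Each $Q$ receives at most $Cr_Q^{1.6}$ visits, and has a strictly smaller concentric cube $Q^-$ containing a multiple site. One obtains a self-avoiding walk $\Gamma^*$ by replacing each excursion of $\Gamma$ in a cube $Q^-$ by a path in $Q^-$ with the same ends. An initial or final excursion is deleted instead.*

**Lemma 3.4.** *For every anchor there is $N\in[n^{10},n^{11}]$ such that:*

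*(a) Given the pieces up to $A_i$, each site receives on average at most $C\log n/n_0$ visits after $S_i$.*

*(b) Fix the walk $\gamma$ and the time $T$ of block $i$, and place $\gamma_0$ at the origin. Each site is then visited by a piece other than $A_i$ with probability at most $C\log n/n_0$.*

*(c) Fix $z\in\mathbb Z^3$ and a piece. The expected number of pairs of visits, one by this piece and one by another, whose positions differ by $z$ is at most $C\log n$.*

*(d) $\Gamma$ is repairable with probability at least $1-N^{-10}$, and $\mathbf E[\mathcal C;\ \Gamma\text{ repairable}]=o(N\log n)$.*

### 3.3 Counting the glued walks

**Proof of Theorem 3.1.**

**The cut.** The repair modifies the walk, so we apply Lemma 3.2 to a sparse skeleton that the repair is unlikely to touch. Let $\mathfrak m$ consist of a uniform lattice symmetry and a set of *marked* sites, each site being marked independently with probability $1/n_0$.

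To form the *skeleton* of a finite walk from $0$, list in order the marked sites that it visits, and apply the symmetry. Join $0$ and these points by shortest paths that adjust the three coordinates in turn. Then continue along a ray.

Let $y$ be the skeleton of $\gamma[0,n]$, and let $k_0$ be least with $M^{k_0}\ge4n_1$. Draw $(\xi,t)$ by the rule of Lemma 3.2. Let $T$ be the first time at which the marked sites of $\gamma[0,T]$ produce $y[0,t]$, with $T=0$ if there is none. This is an anchor. Put
$$H_\xi=H(\xi\mid\gamma,\mathfrak m)=\mathbf E[-\log\Phi(\xi\mid y)].$$

With probability $1-o(1)$, any $n_0^2$ consecutive steps of $\gamma[0,n]$ visit a marked site. In that case $e(y)\le|\gamma\cap B(R+n_0^2)|+n_0^2$. By Cauchy–Schwarz and Lemma 2.3(a), this bound has mean at most $CR^{3/2}\sqrt{\log R}$. Since $e(y)\le2n$ always, we get $\mathbf E\log e(y)\le1.6\log R$.

Let $A=\gamma[-\ell,\theta]$, and let $\bar A$ be the reversal of $\gamma[\theta,n+n_1+\bar\ell]$. Then $\bar A$ is a long piece for the reversed walk and the anchor $n-T$. The independent lengths $\ell$ and $\bar\ell$ are chosen by applying Lemma 3.4 to each anchor. The two pieces determine $\gamma[-\ell,n+n_1+\bar\ell]$, so (H1) gives
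$$h\,\mathbf E|A|+h\,\mathbf E|\bar A|+H_\xi\le H(A,\xi\mid\mathfrak m,\ell)+H\big(\bar A\bigm||\bar A|\big).$$
This is contradicted by the following two bounds:
$$H\big(\bar A\bigm||\bar A|\big)\le h\,\mathbf E|\bar A|+o(\log n),\tag{3.1}$$
$$H(A,\xi\mid\mathfrak m,\ell)\le h\,\mathbf E|A|+H_\xi-c\log n.\tag{3.2}$$

**Proof of (3.1).** Build $\Gamma$ from copies of $\bar A$, and reveal the lengths of all pieces. By (H1), the conditional entropy of $\Gamma$ is at least $N\big(H(\bar A\mid|\bar A|)+h\mathbf E|S|\big)$. It therefore suffices to describe $\Gamma$ at cost $h\mathbf E|\Gamma|+o(N\log n)$.

If $\Gamma$ is not repairable we list its steps, which contributes $O(1)$. Otherwise the description has three parts.

*(i) The walk $\Gamma^*$.* Its length is at most $|\Gamma|+C\mathcal C$, and $|\Gamma|\le3N^2$. By (0.1) and Lemma 3.4(d), the cost is $h\mathbf E|\Gamma|+o(N\log n)$.

*(ii) The junctions.* Map times of $\Gamma$ to times of $\Gamma^*$, sending a replaced excursion to its first vertex. For each piece, give the difference between its durations in the two walks. These $O(N)$ integers have total absolute value at most $C\mathcal C$. By Jensen's inequality they cost $O(N\log\log n)$. The vertices of $\Gamma^*$ now carry labels, which are the original ones outside the cubes $Q^-$.

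*(iii) The cubes.* At most two cubes contain an endpoint of $\Gamma$, and we give their positions directly. In any other cube, two different pieces visit $Q^-$. Hence the vertices just before and after the excursions in $Q^-$ do not all have the same label.

For a vertex $v$ of $\Gamma^*$, let $d(v)$ be its distance to the nearest vertex with another label. Each of these cubes thus contains a vertex $v_Q$ with $d(v_Q)\le2r_Q$. Describe the set $\{v_Q\}$ by including each $v$ independently with odds $\varepsilon d(v)^{-5}$. This costs at most
$$\mathbf E\sum_Q\log\frac{(2r_Q)^5}{\varepsilon}+\varepsilon\,\mathbf E\sum_vd(v)^{-5}.$$
Bound the last sum by the sum of $|v-v'|^{-5}$ over pairs with different labels. Pairs with a vertex in a cube contribute at most $C\mathcal C$. By Lemma 3.4(c), the others contribute at most $CN\log n$ on average.

Given $v_Q$, the cube and the original excursions in it cost $Cr_Q^3$. For fixed $\varepsilon$, part (iii) therefore costs $o(N\log n)+C\varepsilon N\log n$. Letting $\varepsilon\to0$ proves (3.1).

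**Proof of (3.2).** Build $\Gamma$ from copies of $A$. Reveal the $\mathfrak m_i$, the $\ell_i$ and the $|S_i|$, but not the $T_i$. We must describe $\Gamma$, its junctions and the $\xi_i$. Parts (i) and (iii) are unchanged, and so is the non-repairable case.

Let $o_i$ be the time at which block $i$ is at its point $\gamma_0$. The marks $\mathfrak m_i$ are centered at this point. Let $\mathcal G_i$ be the event that $i<N$, that $\Gamma$ is repairable, and that:

1. in $\gamma[0,n]$, and in the first $10n$ steps of $\Gamma$ after $o_i$, any $n_0^2$ consecutive steps visit a site marked by $\mathfrak m_i$;
2. no cube $Q$ visited by $A_i$, $S_i$ or $A_{i+1}$ contains a site marked by $\mathfrak m_i$.

We check that $\mathbf P(\mathcal G_i)=1-o(1)$ for $i<N$. A stretch as in condition 1 contains at least $n_0^2/3$ distinct sites. A union bound over the stretches and the values of $\theta$ settles that condition.

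For condition 2, let $W$ be the set of sites $x$ such that $B(x,\rho_1)$ meets at least two pieces, one of them $A_i$, $S_i$ or $A_{i+1}$. It is enough that $W$ contain no mark. By Lemma 3.4(c), $\mathbf E|W|\le C\rho_1^6\log n$. Let $w_u$ be the intensity of $W$ given $\gamma$ and $T=u$. By Lemma 3.4(b), $w_u\le b:=C\rho_1^3\log n/n_0$. For fixed $\gamma$ and $u$,
$$\mathbf E\exp\Big(\frac1b\sum_{x\text{ marked}}w_u(x)-\frac2{bn_0}\sum_xw_u(x)\Big)\le1 .$$
Sum over $u\le n$ and apply Jensen's inequality. The expected number of marks in $W$ is at most $2\mathbf E|W|/n_0+b\log(n+1)=o(1)$.

We now carry out part (ii) block by block, treating $o_i$ and $o_i+T_i$ as additional junctions. We give the differences of durations, the value $\tau_i$, the position of $\Gamma(o_i)$ relative to its image, and the indicator of $\mathcal G_i$. This costs $O(\log\log n)$ per block on average. Off $\mathcal G_i$, we give $\xi_i$ and $T_i$ directly at cost $O(\log n)$.

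On $\mathcal G_i$, let $y'$ be the skeleton of $\Gamma^*$ after the image of $o_i$, with origin at $\Gamma(o_i)$. It is computable from what has been described. By condition 2, it agrees with the skeleton of $\Gamma$ after $o_i$ until it leaves $B(R)$. In particular $y'[0,t]=y[0,t]$.

We describe $\xi_i$ with the kernel $\Phi(\cdot\mid y')e^{\Psi(\cdot,y')}$ of Lemma 3.2(b). The transcript identifies the marked visit at time $o_i+T_i$, so the description can proceed to the next block.

Let $\beta$ be $A_{i+1}$, transformed by the symmetry in $\mathfrak m_i$. It is symmetric and independent of $(y,\xi_i)$. It starts at most $n_1+n_0$ steps after $o_i+T_i$, and leaves $B(3R)$ within $4n$ steps. By condition 1, the Hausdorff distance in Lemma 3.2(c) is at most $2n_1\le M^{k_0}/2$. So $\xi_i$ costs at most $H_\xi-cK$ on $\mathcal G_i$. As $K\asymp\log n$, comparison with the entropy of the $N$ independent blocks gives (3.2). ∎

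## 4. Alternative choices for the environment

The environment enters the argument only through Lemma 2.2, which holds for general weights.

**Theorem 4.1.** *Let the edges, or the sites, of $\mathbb Z^3$ carry i.i.d. nonnegative, non-constant weights $w$ of mean one. Let $Z_L$ be the sum, over self-avoiding walks of length $L$ from $0$, of the product of the weights along the walk. Then (2.1) holds.*

**Proof.** Let $\mathbf P_\gamma$ size-bias the weights on $\gamma$. In the proof of Lemma 2.2, draw $\gamma$ with probability proportional to its weight, so that (A.1) still holds. Put $p_0=\mathbf P(w>1)$ and $p_1=\mathbf E[w;w>1]>p_0$. Given the weight of an edge, draw its two auxiliary variables with density
$$1+\frac{\mathbf 1\{w>1\}-p_0}{p_1-p_0}\,(f\otimes f-1),$$
which is nonnegative for small $\sigma$. Its average is $1$ under the null and $f\otimes f$ under the size-biased law, as required. For site weights, draw $z_x$ directly by the same formula, with the Poisson kernel $P_\sigma$ in place of $f\otimes f$. ∎

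The argument is by contradiction, and gives no bound on the gap in terms of $1-p$. It uses the difference between the exponents $3/2$ and $2$, and we make no claim in dimension four or higher.

## Appendix A. Proofs of technical results

### Proof of Lemma 2.2

Along a sequence of lengths $L$, an event $\mathcal E=\{Z_L\ge e^{-o(L)}\mathbf EZ_L\}$ has null probability $e^{-o(L)}$. Draw $\omega$ conditioned on $\mathcal E$, and then $\gamma$ uniformly among the open walks. By (0.1), the joint law $\mathbf Q$ satisfies
$$\mathbf Q(\gamma,d\omega)\le e^{o(L)}\mu^{-L}\,\mathbf P_\gamma(d\omega),\qquad\mathbf Q(d\omega)\le e^{o(L)}\,\mathbf P_{\rm null}(d\omega).\tag{A.1}$$
Let $\nu$ be a subsequential limit of the law of $\gamma$ seen from a uniform time. It is stationary and self-avoiding. As $H(\gamma)\ge hL-o(L)$, subadditivity and concavity of entropy give (H1). Both (H1) and (H2) survive averaging over lattice symmetries and reversal, so it remains to prove (H2).

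Let $P_\sigma$ be the Poisson kernel at $\sigma$ on the unit circle, and put $f=1+3(P_\sigma-1)$. Attach to each edge two points of the circle, one for each endpoint. Their joint density is $f\otimes f$ if the edge is open, and $(1-pf\otimes f)/(1-p)$ if it is closed. Both are nonnegative for small $\sigma$.

Let $z_x$ be a uniform choice among the six points attached to $x$. Under the null, the $z_x$ are independent and uniform. Under $\mathbf P_\gamma$ they are independent, with density $P_\sigma$ at interior sites of $\gamma$ and uniform off $\gamma$.

Let $F$ be a statistic of norm one, in the variables of $B(r)$. Let $G_x$ be $\log\max(|F|^2,1)$, evaluated on the variables around $x$. It is bounded, and $\mathbf E_{\rm null}e^{G_x}\le2$. Since $\log|F|$ is subharmonic in each variable,
$$\mathbf E_\gamma G_x\ge2\log F[\gamma-x]$$
whenever $B(x,r)$ contains no endpoint of $\gamma$.

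Suppose that $\delta=\nu(F[\gamma]\ge\lambda)>0$. This event is an increasing union of cylinder events. So, with $\mathbf Q$-probability at least $\delta/4$, at least $\delta L/2$ sites $x$ of $\gamma$ satisfy $F[\gamma-x]\ge\lambda$. Among them, select $m=\lfloor c\delta L/r^3\rfloor$ sites whose cubes $B(x,r)$ are disjoint and avoid the endpoints. By Hoeffding's inequality and the first bound in (A.1), their variables satisfy
$$\textstyle\sum G_x\ge(2\log\lambda-1)m,$$
except with $\mathbf Q$-probability $o(1)$.

In their order along $\gamma$, the selected sites have increments of total $\ell^1$-length at most $L$. There are at most $(CL/m)^{3m}$ such sequences. The null probability that one of them has disjoint cubes and satisfies the last inequality is at most
$$(CL/m)^{3m}(2e/\lambda^2)^m .$$
By the second bound in (A.1), this is at least $e^{-o(L)}$. Hence $\lambda^2\le C(r^3/\delta)^3$, which is (H2). ∎

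### Proof of Lemma 2.3

(a) Let $F_D=\prod_{x\in D}(1+\sigma z_x)$. Then $\langle F_D,F_{D'}\rangle=(1+\sigma^2)^{|D\cap D'|}$, and $\langle V,F_D\rangle=V[D]$ for multi-affine $V$. Choose $f=f(\Gamma)\in[0,1]$ minimizing
$$\|\mathbf E fF_\Gamma\|^2+4\lambda^2\,\mathbf E(1-f)^2,$$
and put $V=\mathbf EfF_\Gamma$. Comparison with $f=0$ gives $\|V\|\le2\lambda$.

Where $f<1$, first-order optimality gives $V[\Gamma]\ge4\lambda^2(1-f)$. So $f<1/2$ implies $V[\Gamma]\ge\lambda\|V\|$, which has probability at most $\delta$. Define $f',V'$ likewise for $\Gamma'$. Then
$$\mathbf E\big[ff'(1+\sigma^2)^{|\Gamma\cap\Gamma'|}\big]=\langle V,V'\rangle\le4\lambda^2,$$
and Markov's inequality gives the first bound. For the others, take $\lambda=(1+\sigma^2)^{u/4}$ and integrate, noting that $\|g_\Gamma\|^2$ is the mean overlap of two independent copies.

(c) Let $F=\exp\sum_Da_Dz^D$, keeping only the sets $D$ in the support of $\Gamma$. The polynomials of distinct cells are independent on the torus, centered, and bounded by one. As $e^v\le1+v+2v^2$ for $|v|\le2$, we get $\log\|F\|\le2\sum a_D^2$. The hiding property gives $\mathbf E\log F[\Gamma]\le\log\|F\|+C\log\Lambda$, which is the first claim. For the second, take $a_D=\sigma^q\mathbf P(D\subset\Gamma)/4$ for $|D|=q$.

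(b) Take $F=\exp(a\sum_{x\in Q}z_x)$ with $a=\sigma u/(4|Q|)$, and use the same norm bound with singleton cells. ∎

### Proof of Lemma 3.2

**The rule.** Let $M$ be a large multiple of $10$, and let $J=\lceil M^{1.9}\rceil$. The state is a time $s$ and a level $k$, initially $(0,K)$. The rule stops when $k\le k_0+1$, and $t$ is the final value of $s$.

In one step, let $\zeta$ be the first time after $s$ at distance $M^k/10$ from $y_s$. Draw $j$ uniformly in $\{0,\dots,J-1\}$.

- With probability $0.99$ the step is *ordinary*. Put $\alpha_0=s$, and let $\alpha_{i+1}$ be the first time after $\alpha_i$ at distance $M^{k-1}$ from $y_{\alpha_i}$. Move to $(\min(\alpha_j,\zeta),k-1)$.
- With probability $0.01$ the step is a *probe*. Choose a uniform coordinate, and put $r=3M^{k-1}$ and $\phi_0=s$. Let $U_i$ be this coordinate of $(y_{\phi_i}-y_s)/r$. Call *outward* the direction of the sign of $U_i$, or the positive one if $U_i=0$. Let $\phi_{i+1}$ be the first time after $\phi_i$ at which the coordinate has moved outward by $r+M^{k-2}$ or inward by $r-M^{k-2}$. Move to $(\min(\phi_j,\zeta),k-2)$.

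A step is *capped* if the minimum equals $\zeta$. The transcript records, for each step, its type, its coordinate, whether it is capped, and $j$ if it is not. From a state at level $k$, the rule moves by less than $M^k/5$ in all its remaining steps.

In a probe, let $Y_i=|U_i|$ if $\phi_{i+1}<\zeta$ and the move is outward, and let $Y_i=-|U_i|$ otherwise. The *gain* of a step is
$$\psi=\mathbf 1\{\text{ordinary, capped}\}-\tfrac1{20}-\tfrac54\,Y_j\,\mathbf 1\{\text{probe, not capped}\}.$$
We set $\Psi=\delta\sum\psi$, summed over the steps, for a small constant $\delta$. Property (a) is immediate.

**Proof of (b).** Fix $y$, a state and a coordinate. Let $i^*$ be the last index $i<J$ with $\phi_i<\zeta$. We have $|U_i|\le M/30$ for $i\le i^*$, and $U_{i+1}^2-U_i^2\le2Y_i+2$ for $i<i^*$. Summing,
$$\frac1J\sum_{i\le i^*}Y_i\ge\frac{U_{i^*}^2}{2J}-2 .$$
If an ordinary step cannot be capped, this gives $\mathbf E\psi\le-\frac1{20}+\frac2{80}=-\frac1{40}$.

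Otherwise $\zeta\le\alpha_{J-1}$. Each interval $(\phi_i,\phi_{i+1}]$ contains one of the times $\alpha_{i'}$, because the coordinate moves by more than $2M^{k-1}$ during it. Hence $\phi_{i^*+1}\ge\zeta$. For a coordinate that realizes the exit at $\zeta$, it follows that $|U_{i^*}|\ge M/40$. Thus
$$\mathbf E\psi\le1-\tfrac1{40}-M^2/(10^6J)\le-\tfrac1{40}$$
for large $M$.

As $\psi$ is bounded, a small $\delta$ gives $\mathbf Ee^{\delta\psi}\le1$ from every state. Iteration gives (b).

**Proof of (c).** After an uncapped step with index $j$, the rule ends before $\alpha_{j+1}$, respectively $\phi_{j+1}$. So, given $y$, the transcript is determined by $t$ and by eight possibilities per step. Its entropy is at most $K\log8+\log e(y)$.

Each uncapped ordinary step adds at least $\log J$ to $-\log\Phi$. Their expected number is therefore at most $0.86K$, for large $M$. The expected number of ordinary steps is at least $0.98K-k_0-1$. Hence at least $0.1K$ of them are capped on average.

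Consider an uncapped probe at level $k$. We have $|y_t-y_{\phi_j}|<M^{k-2}/5$ and $k-2\ge k_0$. On $\mathcal G$, if $Y_j>0$ when computed in $y'$, then the corresponding coordinate of $\beta$ moves outward by $r$ before it moves inward by $r$. Given $(y,\xi)$, this has probability at most $1/2$, by symmetry. So the $Y_j$ have total expectation at most $o(K)$ on $\mathcal G$, and
$$\mathbf E[\Psi(\xi,y')\mathbf 1_{\mathcal G}]\ge\delta\,(0.1-0.05-o(1))K .\qquad∎$$

### Proof of Lemma 3.3

**The cubes.** Start with the cubes $B(x,C_0\rho(x))$, for $x$ multiple and $C_0$ a large integer, and assign $x$ to its cube. When two cubes of radii $r'\ge r''$ meet, enclose them in a cube of radius $r'+r''+1$. Enlarge this radius by $\lceil4r'^{\,0.9}\rceil$, and merge the assignments.

The new radius $r$ is at most $3r'$, and all assigned sites have depth at least $r^{0.9}$. By concavity,
$$r^{0.1}\le r'^{\,0.1}+0.1\,r''^{\,0.1}+0.5\le r'^{\,0.1}+r''^{\,0.1}.$$
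So every cube satisfies $r^{0.1}\le\sum(C_0\rho(x))^{0.1}$, the sum being over its assigned sites.

If $r\le\rho_1/4$, the cube lies in an uncrowded cube of radius at most $4r$ around an assigned site. It then has at most $(4r)^{1/40}$ multiple sites and $(4r)^{1.6}$ visits. Hence $r\le C\max\rho(x)^2\le C\rho_0^2$. By induction the condition $r\le\rho_1/4$ persists, and the process ends with disjoint cubes satisfying the bound on $\mathcal C$.

In each final cube, some layer of depth between $1$ and $r^{0.9}/2$ receives at most $k=\lceil Cr^{0.7}\rceil$ visits. Let $Q^-$ be the cube bounded by this layer. Its radius exceeds $100k$, and its multiple sites have depth greater than $k$. Delete any initial or final excursion in $Q^-$.

**The rerouting.** Center $Q^-$ at $0$. Let $\mathcal Z$ be the set of its boundary sites visited by $\Gamma$, so that $|\mathcal Z|\le k$. Define
$$\mathcal W=\{(0,a,0):1\le a\le k+1\},\qquad\mathcal K=[1,k+1]^2\times\{0,1\}.$$
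Let $\mathcal X$ be a smallest set of sites meeting every path from $\mathcal Z$ to $\mathcal W$ in $Q^-\setminus\mathcal K$. Then $|\mathcal X|\le k$. Let $\mathcal A$ be the set of sites reachable from $\mathcal Z\setminus\mathcal X$ in $Q^-\setminus(\mathcal K\cup\mathcal X)$.

We claim that all sites of $\mathcal A$ have depth less than $k$. For each face, one of the $k+1$ parallel sections nearest to it avoids $\mathcal X$. The union of six such sections is connected and avoids $\mathcal K$. One of the sections $\{x_2=a\}$, with $1\le a\le k+1$, also avoids $\mathcal X$. With $\mathcal K$ removed, it is connected and joins this union to $\mathcal W$. A path from the boundary to depth $k$ meets the union, so it cannot lie in $\mathcal A$. This proves the claim.

By minimality, each site of $\mathcal X$ is in $\mathcal Z$ or adjacent to $\mathcal A$. So $\mathcal A\cup\mathcal X$ contains no multiple site.

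Put $\mathcal R=Q^-\setminus(\mathcal A\cup\mathcal X)$. By Menger's theorem, there are $|\mathcal X|$ disjoint paths from $\mathcal Z$ to $\mathcal W$ in $Q^-\setminus\mathcal K$. Each passes through exactly one site of $\mathcal X$, and stays in $\mathcal R$ afterwards.

The walk enters and leaves $\mathcal R$ only through $\mathcal X$. Consider its maximal portions in $\mathcal R\cup\mathcal X$ that meet $\mathcal R$. There are at most $k/2$, and all their ends are distinct sites of $\mathcal X$. For the $i$-th portion, follow the Menger paths from its two ends to $(0,a,0)$ and $(0,a',0)$. Join these two sites by the straight segments
$$(0,a,0)\to(i,a,0)\to(i,a,1)\to(i,a',1)\to(i,a',0)\to(0,a',0).$$
These replacements are disjoint from each other and from the retained part of the walk. ∎

### Proof of Lemma 3.4

We need two further lemmas. The first controls returns of the concatenation to an earlier block.

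**Lemma A.1.** *Let $P$ be a probability on $\mathbb Z^3$, invariant under lattice symmetries, with $\|P\|^2\le1/3$. Then $\sum_{j\ge2}\sup_xP^{*j}(x)\le C\|P\|^2$.*

**Proof.** The Fourier transform $\hat P$ is real. Put $\varphi=(1-\hat P^2)^{1/2}$. With normalized measure on the torus, the sum is at most $2\int\hat P^2/\varphi^2$.

For independent samples $X,X'$ of $P$, we have $\varphi(v)^2=\frac12\mathbf E|1-e^{iv\cdot(X-X')}|^2$. So $\varphi$ is subadditive. Let $b(\delta)$ be the measure of $\{s:\varphi(se_1)\le\delta\}$. As $\hat P^2\ge7/16$ on $\{\varphi\le3/4\}$, we have $b(1/4)^3\le\frac{16}7\|P\|^2<1$.

Closed nonempty subsets of the circle satisfy $|I+I'|\ge\min(1,|I|+|I'|)$ [Kne56]. Hence $b(\delta)\le C\delta\,b(1/4)$ for $\delta\le1/4$. By symmetry, $\varphi(2v_ie_i)\le2\varphi(v)$. So, for $\delta\le1/8$, the set $\{\varphi\le\delta\}$ has measure at most $b(2\delta)^3\le C\delta^3\|P\|^2$.

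Therefore $\int_{\varphi\le1/8}\varphi^{-2}\le C\|P\|^2$. The rest of the integral is at most $64\|P\|^2$. ∎

Let $\pi$ be the law of the displacement of a short piece. It is the intensity of $\gamma[1,n_0]$ divided by $n_0$, so $\|\pi\|\le C\sqrt{\log n}/n_0$. The second lemma improves the bound $C\log n$ on coincidences, after smoothing by $\pi$.

**Lemma A.2.** *Let $g$ be the intensity of $\gamma\cap B(3N)$, with $N\le n^{11}$. Then $\|g*\pi\|^2=o(\log n)$.*

**Proof.** Take independent $\gamma,\gamma'\sim\nu$ and $X,X'\sim\pi$, and put $I=(\gamma+X)\cap(\gamma'+X')$. The quantity to bound is the expected number of $x\in I$ with $|x-X|,|x-X'|\le3N$. Fix integers $m$ and $r$, and distinguish three cases.

If $|I|\le m$, there are at most $m$ such sites.

Next consider those with $|I\cap B(x,r)|\le m<|I|$. Move the origin of both walks to $x$, by stationarity. The expected count becomes $\mathbf E[\mathbf 1_{\mathcal E}\,|I'|]$. Here
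$$\mathcal E=\{|\gamma\cap\gamma'\cap B(r)|\le m<|\gamma\cap\gamma'|\},$$
and $I'$ is the intersection of $(\gamma\cap B(3N))-X$ with $(\gamma'\cap B(3N))-X'$. By Lemma 2.3(a), this is at most $C\,\mathbf P(\mathcal E)^{1/2}\log n$. Also $\mathbf P(\mathcal E)\to0$ as $r\to\infty$.

Each remaining site belongs to at least $m$ pairs of sites of $I$ at distance at most $r$. Such a pair lies in one cell of one of eight shifted partitions into cubes of side $4r$. The set $(\gamma\cap B(4N))+X$ is $n^C$-hidden, with intensity at most $C\log n/n_0$. Lemma 2.3(c), with $q=2$, bounds the expected number of pairs by $C\log n$, where $C$ does not depend on $r$. These sites contribute at most $C\log n/m$.

Let $n$, then $r$, then $m$ tend to infinity. ∎

**Choice of $N$.** Seen from either end, each piece is $n^C$-hidden. For the end of a long piece, this follows from a union bound over $\theta$. All the corresponding intensities therefore have norm at most $C\sqrt{\log n}$.

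The same holds for $\gamma[-2n^{11},0]-\gamma_\theta$. Its intensity dominates the sum of the intensities of $\gamma[-2N,-N-1]-\gamma_\theta$, over the powers of two $N\in[n^{10},n^{11}]$. These functions are nonnegative, and there are at least $c\log n$ of them. So one has norm at most $C$, and we fix this $N$.

The displacement of a long piece, and hence of a block, now has a law of norm at most $C/N$. Call blocks $i$ and $j$ *distant* if $|i-j|\ge3$, and *close* otherwise. Let $P$ be the law of the displacement of a block. By Lemma A.1,
$$\sum_{j:\,|i-j|\ge3}\ \sup_xP^{*(|i-j|-1)}(x)\le C/N^2.\tag{A.2}$$

**Proof of (a), (b) and (c).** A block has at most $3N$ steps. By (A.2), distant blocks contribute at most $C/N$ in (a) and (b), and at most $C$ in (c). For close blocks we use $\sup(f*f')\le\|f\|\|f'\|$.

- In (a), each close piece contributes at most $C\|\pi\|\sqrt{\log n}$.
- In (b), the pieces after $S_i$ are covered by (a), and $S_i$ contributes at most $n_0/n_1$. The point $\gamma_{-\ell}$ is uniform among $N$ sites, so earlier close pieces contribute at most $C\sqrt{\log n/N}$.
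- In (c), each close piece contributes at most $C\log n$.

A short piece is separated from any non-adjacent piece by a whole long piece. For pairs of this kind, the same computation improves the bound in (c) to $N^{-1/2}$.

**Repairability.** Outside an event of probability $N^{-10}$, three properties hold.

- Any two pieces share at most $C\log n$ sites, by Lemma 2.3(a).
- No piece has more than $r^{1.55}$ sites in a cube of radius $r\in[\rho_0,\rho_1]$, by Lemma 2.3(b).
- Each cube of radius $\rho_1$ meets at most $C\log n$ pieces. Indeed, by (a), given the pieces up to $A_i$, it is met after $S_i$ with probability at most $1/2$. The number of visiting blocks thus has a geometric tail.

A cube of radius $r\in[\rho_0,\rho_1]$ then has at most $C\log^3n<r^{1/40}$ multiple sites. It receives at most $Cr^{1.55}\log n<r^{1.6}$ visits. So $\Gamma$ is repairable.

It remains to bound $\mathbf E\sum\rho(x)^6$ on the repairable event by $o(\log n)$ per block. We classify the multiple sites $x$ by the pieces that meet $B(x,\rho_0)$.

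**Three long pieces, or a short piece and a non-adjacent piece.** By (a), (c) and the improved form of (c), there are on average at most $C\rho_0^9\log^2n/n_0$ such sites per block. As $\rho(x)\le\rho_0$, they contribute $o(1)$.

**Only $A_i$, $S_i$ and $A_{i+1}$, with $S_i$ present.** We first show that, for every statistic $F$ of norm one,
$$\mathbf P\big(F[(\gamma-\gamma_\theta)\cap B(3n_0)]\ge n_0^{40}\big)\le2n_0^{-10}.\tag{A.3}$$
Call a time $v$ bad if $F[(\gamma-\gamma_v)\cap B(3n_0)]\ge n_0^{40}$. We may restrict $F$ to the variables of $B(3n_0)$.

Suppose that, for some $u\le n$, a fraction greater than $n_0^{-10}$ of the times in $[u,u+n_1]$ are bad. Select $m=\lfloor cn_0^2\rfloor$ of them whose cubes of radius $3n_0$ are disjoint. Relative to $\gamma_u$, their positions form one of at most $(Cn_1/m)^{3m}\le(Cn_0^{39})^m$ sequences.

Let $F^*$ be the sum, over these sequences, of the product of the corresponding translates of $F$. Then $F^*[\gamma-\gamma_u]\ge2^m\|F^*\|$. By (H2) and a union bound over $u$, this has probability at most $Cn\,n_1^3\,2^{-2m/3}\le n_0^{-10}$. Averaging over $\tau$ proves (A.3).

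By (H2), the same bound holds for $S_i$ seen from either end, and for $A_{i+1}$ seen from its start. Apply Lemma 2.3(a) and (b) within distance $2n_0$ of the end of $A_i$. Outside an event of probability $n_0^{-6}$, the three pieces have at most $C\log n_0$ multiple sites there. They also crowd no cube there with radius between $(C\log n_0)^{40}$ and $\rho_0$. The contribution is therefore at most
$$(\log n_0)^C+Cn_0^{-3}\rho_0^6=o(\log n).$$

**Two long pieces in distant blocks.** Fix a time in each piece. Superpose the two underlying stationary walks at these times, and let $\rho$ be the largest crowded dyadic radius, at most $\rho_1$, around the common point. By (H2) and Lemma 2.3, $\mathbf P(\rho\ge r)\le C\exp(-cr^{1/40})$. So $\mathbf E\rho^6\le C$.

The intermediate blocks are independent of the two walks. There are at most $9N^2$ pairs of times, so (A.2) bounds the contribution by a constant.

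**Two long pieces in close blocks.** Put the origin at the end of the earlier piece $A$, and let $A'$ be the later one. They are independent and $n^C$-hidden. Since a short piece lies between them, $\sup g_{A'}\le C\log n/n_0$. By Lemma A.2,
$$\mathbf E|A\cap A'|\le\|g_A\|\,\|g*\pi\|=o(\log n).\tag{A.4}$$

Let $q=600$ and $r\le\rho_0$. Each cube $B(x,r)$ lies in a cell $Q$ of one of eight shifted partitions into cubes of side $4r$. For each partition, Lemma 2.3(c) gives $\sum_{|D|=q}\mathbf P(D\subset A')^2\le C\log n$. We apply Lemma 2.3(c) to $A$ with three choices of coefficients:

- $a_D=\mathbf P(D\subset A')$, for $|D|=q$;
- $a_D=|Q|^{-q/2}\,\mathbf P(A'\cap Q\ne\emptyset)$, for $D\subset Q$ and $|D|=q$;
- $a_{\{x\}}=|Q|^{-q/2}\,\mathbf E\binom{|A'\cap Q|}q$, for $x\in Q$.

They are admissible because $|Q|^{q+1}\sup g_{A'}\le1$. By Cauchy–Schwarz, $\sum a_D^2$ is at most $C\log n$ in the first case and $Cr^3\log n$ in the other two. We obtain
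$$\sum_Q\mathbf E\binom{|A\cap A'\cap Q|}q\le C\log n$$
and
$$\sum_Q\mathbf E\Big[\mathbf 1_{\{A'\cap Q\neq\emptyset\}}\binom{|A\cap Q|}q+\mathbf 1_{\{A\cap Q\neq\emptyset\}}\binom{|A'\cap Q|}q\Big]\le Cr^{3q/2+3}\log n .$$

Suppose that $x\in A\cap A'$ and that $B(x,r)$ is crowded. Its cell then has more than $r^{1/40}$ common sites, or more than $r^{1.6}/2$ sites of one piece. For $r$ larger than an absolute constant, Markov's inequality bounds the expected number of such $x$ by
$$Cr^3\big(r^{-q/40}+r^{3-q/10}\big)\log n\le Cr^{-12}\log n .$$
With (A.4), for every large fixed $r'$, the contribution is at most $r'^{\,6}\,o(\log n)+Cr'^{\,-6}\log n$. Letting $r'\to\infty$ completes the proof of (d). ∎
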